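\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathds{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\gH}{\mathfrak{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eGP}{e_{\rm GP}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\allowdisplaybreaks

\title[A universal bound for the Gross-Pitaevskii approximation]
{Ground states of bosonic systems: A universal error bound for the Gross-Pitaevskii approximation}
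\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ bosons in three dimensions with a repulsive interaction of scattering length $a$ and range $R$. We prove that the ground state energy per particle equals the Gross-Pitaevskii energy $e$ up to a relative error $C(a\sqrt e+R^2e)$, provided $a\sqrt e$ is small. The constants are absolute: they do not depend on the particle number, the container, the trap, the magnetic field or the interaction, which may have a hard core. Both error terms are of optimal order. The bound covers the Gross-Pitaevskii, Thomas-Fermi and thermodynamic limits at once, with or without vortices. It comes with a quantitative de Finetti representation of low-energy states, and it has a two-dimensional analogue. The proof combines a partial measurement of the low-energy modes with a Jastrow state of prescribed density.
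\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Gross-Pitaevskii (GP) theory describes a dilute Bose gas by one wave function, and its interaction by one number. It is expected to be accurate whenever the scattering length and the range of the force are small compared with the de Broglie wavelength. This criterion mentions neither the particle number, nor the shape of the trap, nor the rotation.

Rigorous derivations have a different form. They follow a sequence of systems along a prescribed scaling, and their errors depend on the external fields. In the presence of a magnetic field, convergence of energies and states in the GP scaling was proved by Lieb and Seiringer \cite{LS06}, and in a simpler and more general way by Nam, Rougerie and Seiringer \cite{NRS}. The purpose of this paper is to replace their limit theorem by an inequality with an absolute constant, which applies to each individual system and whose error has the optimal order.

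Let $\Omega\subset\R^3$ be a non-empty open set, possibly all of $\R^3$, and let $\gH=L^2(\Omega)$. On $\bigotimes^N_{\rm sym}\gH$ we consider
\[
H_N=\sum_{j=1}^N h_j+\sum_{1\le j<k\le N}w(x_j-x_k),\qquad h=(-i\nabla+A)^2+V .
\]
Here $h$ is defined by closing its quadratic form on $C_c^\infty(\Omega)$, and we only assume
\begin{equation}\label{eq:AV}
A\in L^2_{\rm loc}(\R^3,\R^3),\qquad 0\le V\in L^1_{\rm loc}(\R^3).
\end{equation}
No confinement is required. The interaction satisfies
\begin{equation}\label{eq:w}
w:\R^3\to[0,\infty]\ \text{ is measurable, even, and integrable outside some ball,}
\end{equation}
and does not vanish almost everywhere. We understand $H_N$ as a quadratic form and denote by $E_N$ its infimum over normalized vectors.

The scattering length $a\in(0,\infty)$ of $w$ is given by
\begin{equation}\label{eq:scat}
8\pi a=\inf\Big\{\int_{\R^3}2|\nabla f|^2+w|f|^2\ :\ 1-f\in\dot H^1(\R^3)\Big\}.
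\end{equation}
Since $w$ is not scaled with $N$, the GP functional and its energy read
\[
\cE_{\rm GP}(u)=\langle u,hu\rangle+4\pi Na\int|u|^4,\qquad \eGP=\inf_{\|u\|=1}\cE_{\rm GP}(u).
\]
The length $\eGP^{-1/2}$ plays the role of the de Broglie wavelength. We compare the range of $w$ with it through
\begin{equation}\label{eq:eta}
\eta=\inf_{R\ge0}\Big\{R^2\eGP+\frac1a\int_{|x|>R}\min\{1,\eGP|x|^2\}\,w(x)\,dx\Big\}.
\end{equation}
In particular $\eta\le R^2\eGP$ if $w$ vanishes for $|x|>R$. Our main result is the following.

\begin{theorem}[\textbf{Universal error bound}]\label{thm:energy}\mbox{}\\
There are absolute constants $C,c_*>0$ such that, for every $N\ge1$, every $\Omega$ and all $A,V,w$ satisfying \eqref{eq:AV} and \eqref{eq:w},
\begin{equation}\label{eq:lower}
\boxed{\ E_N\ge N\eGP\big(1-Ca\sqrt{\eGP}-C\eta\big).\ }
\end{equation}
If $a\sqrt{\eGP}\le c_*$, then also
\begin{equation}\label{eq:upper}
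\boxed{\ E_N\le N\eGP\big(1+Ca\sqrt{\eGP}\big).\ }
\end{equation}
\end{theorem}

The same parameters control the states. We write $\gamma_\Psi^{(k)}$ for the $k$-particle density matrix of $\Psi$, normalized to have trace one.

\begin{theorem}[\textbf{Structure of low-energy states}]\label{thm:states}\mbox{}\\
Assume in addition that $h$ has compact resolvent. Let $\Psi$ be normalized with $\langle\Psi,H_N\Psi\rangle\le(1+\delta)N\eGP$ for some $\delta\ge0$, and put
\[
\theta=\delta+a\sqrt{\eGP}+\eta+N^{-1}\Tr\1(h\le15\eGP).
\]
Then there is a Borel probability measure $\mu$ on the unit sphere of $\gH$ such that, for all $k\le N$,
\begin{equation}\label{eq:states}
\boxed{\ \int\cE_{\rm GP}\,d\mu\le(1+C\theta)\eGP,\qquad
\Tr\Big|\gamma^{(k)}_\Psi-\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\,d\mu(u)\Big|\le C_k\sqrt\theta .\ }
\end{equation}
Moreover, for every operator $0\le O\le1$ on $\gH$,
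\begin{equation}\label{eq:depl}
\Tr\big(O\gamma_\Psi^{(1)}\big)\le2\int\langle u,Ou\rangle\,d\mu(u)+C\theta .
\end{equation}
The constant $C$ is absolute and $C_k$ depends only on $k$.
\end{theorem}

Nothing is assumed about uniqueness or non-degeneracy of GP minimizers. Let us compare these statements with earlier work, regime by regime.

In the \emph{GP scaling}, $h$ is fixed and the interaction is $N^2w(N\cdot)$. Convergence was proved in \cite{LSY00,LS02} for $A=0$, and in \cite{LS06,NRS} for general $A$. For $A=0$, the rate $E_N=N\eGP+O(1)$ was obtained in \cite{BBCS} on the torus and in \cite{NNRT,BSS1} in traps, for integrable interactions. In that setting the term of order one is also known \cite{BSS2,NT}. Non-radial and infinite-range interactions are studied in \cite{RT}. Our theorems contain the main theorem of \cite{NRS}, without its growth condition on $A$, and give the $O(1)$ error uniformly over all fields with bounded GP energy; see Corollary \ref{cor:GP}.

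In the \emph{Thomas-Fermi regime} $Na\to\infty$, the leading order of the energy was derived in \cite{LSY00} and, with rotation, in \cite{BCPY}. Whether GP theory also gives the subleading terms for a rotating gas is raised in \cite[Section 6]{Yng}. For $R=O(a)$, Theorem \ref{thm:energy} shows that every contribution to $\eGP$ that is large compared with $a\eGP^{3/2}$ is a contribution to $E_N/N$, at any speed of growth of $Na$ that keeps $a\sqrt{\eGP}$ small.

In the \emph{thermodynamic limit} at density $\rho$, with $A=V=0$, one has $\eGP\to4\pi a\rho$. Our error then has the Lee-Huang-Yang order $\sqrt{\rho a^3}$. For this homogeneous system, bounds of that order are due to Brietzke, Fournais and Solovej \cite{BFS} (lower bound) and to Basti et al.\ \cite{BCGOPS} (upper bound for hard spheres). These are the results closest to ours, and we do not use them. The exact coefficient is known in the homogeneous case \cite{FS1,FS2,BBCOS1,BBCOS2}. We do not compute a coefficient here. In our generality even the sign of the correction depends on the fields, as the examples in Section \ref{sec:sharp} show. These examples also prove that no error term in Theorem \ref{thm:energy} can be improved in order. The two-dimensional version is Theorem \ref{thm:2D}.

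\section{Overall strategy}\label{sec:overall}

We begin with three reductions, which remain in force in Sections \ref{sec:overall}--\ref{sec:upper}.

First, \emph{$h$ has compact resolvent}. Indeed, replace $\Omega$ by $\Omega\cap\{|x|<n\}$. Multiplying trial functions by a smooth cut-off in each variable shows that $E_N$ and $\eGP$ converge to their original values as $n\to\infty$. Also, $\eta$ is a continuous function of $\eGP>0$, and \eqref{eq:lower} is trivial if $\eGP=0$. With compact resolvent, $\eGP$ is attained and positive.

Second, \emph{$w$ is bounded and compactly supported}. Let $w_n=\min\{w,n\}\1(|x|\le n)$. Minimizers of \eqref{eq:scat} for $w_n$ have a subsequence along which $1-f$ converges weakly in $\dot H^1$ and almost everywhere, so $a_n\uparrow a$ by Fatou's lemma. The same argument, with the compact resolvent, gives $E_N(w_n)\uparrow E_N(w)$. The GP functionals differ by a factor between $a_n/a$ and $1$, and $\eta_n\le(a/a_n)\eta$. Hence Theorem \ref{thm:energy} passes to the limit. Since $w_n\le w$ and $\theta>0$, Theorem \ref{thm:states} follows from the same statement for one sufficiently large $n$.

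Third, both theorems are invariant under dilations, so \emph{we choose units in which $\eGP=1$}.

\medskip
\noindent\textbf{Notation.} The letter $C$ denotes absolute constants. Functions on $\Omega$ are extended by zero. We put
\[
g=4\pi a,\qquad L^2=\frac3{2g},\qquad P=\1(h\le15),\qquad Q=1-P,
\]
\[
\cE(\phi)=\langle\phi,h\phi\rangle+g\int|\phi|^4,\qquad\text{so that}\qquad\min_{\|\phi\|^2=N}\cE(\phi)=N .
\]
Let $(\xi_i)$ be an orthonormal basis of eigenfunctions of $h$, with eigenvalues $\eps_i$.

The external fields enter the lower bound only through the diamagnetic inequalities (see e.g.\ \cite{HS})
\begin{equation}\label{eq:dia}
|e^{-th}u|\le e^{t\Delta}|u|,\qquad\|\nabla|u|\|^2\le\langle u,hu\rangle,
\end{equation}
where $\Delta$ is the Laplacian on the whole space. They have three consequences. The first is Sobolev's inequality $\|u\|_4^2\le C\langle u,(h+1)u\rangle$. The second follows from $\|u\|_\infty\le C\|e^hu\|\le C\|u\|$ for $u\in P\gH$: the vector $P_x=\sum_{\eps_i\le15}\overline{\xi_i(x)}\,\xi_i$ satisfies
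\begin{equation}\label{eq:Px}
\|P_x\|^2=\sum_{\eps_i\le15}|\xi_i(x)|^2\le C\quad\text{for a.e. }x .
\end{equation}
The third concerns the truncation $\hat u=u\min\{1,L/|u|\}$. Since $|e^{-th}\hat u|\le L$, we have $\Re\langle u-\hat u,(1-e^{-th})\hat u\rangle\ge0$, and so $\langle\hat u,(1-e^{-th})\hat u\rangle\le\langle u,(1-e^{-th})u\rangle$. Dividing by $t\to0$ gives $\langle\hat u,h\hat u\rangle\le\langle u,hu\rangle$. With our choice of $L$ we obtain
\begin{equation}\label{eq:trunc}
\cE(u)\ge\langle u,hu\rangle+g\int\big(2|\hat u|^2|u|^2-|\hat u|^4\big)\ge\cE(\hat u)+3\big(\|u\|^2-\|\hat u\|^2\big).
\end{equation}

\medskip
\noindent\textbf{Step 1 (Two-body scattering).} All that we need to know about $w$ is contained in the next lemma.

\begin{lemma}[\textbf{Scattering functions}]\label{lem:scat}\mbox{}\\
{\rm(i)} There is an even continuous function $f_0\ge0$ such that $\nu:=wf_0$ satisfies
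\[
\int\nu=2g,\qquad f_0+(2-2\Delta)^{-1}\nu\le1\quad\text{on the support of }w .
\]
{\rm(ii)} If $2a\le\ell\le1$, there is an even Lipschitz function $f\le1$ with $\inf f>0$ such that, with $q=1-f^2$,
\[
\|q\|_1\le Cg\ell^2,\qquad\|q\|_2+\|\nabla f\|_1+\|\nabla f\|_{4/3}\le Cg,
\]
\[
\int|\nabla f|^2+\tfrac12wf^2\le g(1+Cg/\ell).
\]
\end{lemma}

\begin{proof}
The minimizer $f_0$ of \eqref{eq:scat} is even, takes values in $[0,1]$ and solves $2\Delta f_0=wf_0$. Thus $\omega:=1-f_0=\nu*(8\pi|x|)^{-1}$, and testing the equation with $\omega$ gives $\int\nu=8\pi a$. Since the kernel of $(2-2\Delta)^{-1}$ is smaller than $(8\pi|x|)^{-1}$, this proves (i). Moreover $f_0$ is Lipschitz, tends to $1$ at infinity, and is positive by Harnack's inequality.

For a set $B$ of finite measure, Minkowski's inequality and rearrangement give
\[
\|\omega\|_{L^r(B)}\le Ca|B|^{\frac1r-\frac13}\quad(r=1,2),\qquad
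\|\nabla\omega\|_{L^r(B)}\le Ca|B|^{\frac1r-\frac23}\quad(r=1,\tfrac43).
\]
For $B=\{\omega>a/\ell\}$, the first bound with $r=1$ implies $|B|\le C\ell^3$. Let $f=\min\{1,f_0/(1-a/\ell)\}$. Then $q\le2\omega\1_B$ and $|\nabla f|\le2|\nabla\omega|\1_B$, and the last integral in (ii) is at most $g(1-a/\ell)^{-2}$.
\end{proof}

\noindent\textbf{Step 2 (Conditioning).} We send the modes in $P\gH$ through a beam splitter and measure one output with coherent states. Given the outcome, the field operator has a mean value $m\in\gH$, which is our candidate for the GP wave function. The averaged conditional energy is exactly the original one, and the fluctuations in each measured mode are bounded on average. Coherent states were used for the GP limit in \cite{LS06}, following \cite{LSY05}. The idea of reducing correlations by conditioning on a partial observation comes from information-theoretic de Finetti theorems \cite{BH,Rou} and from stochastic localization \cite{Eldan}.

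\medskip
\noindent\textbf{Step 3 (Pairing estimate).} In a conditional state we bound the interaction from below by a linear function of the two-point expectation of the field. The fluctuations of the high modes are then handled by completing a square, as in Bogoliubov theory; see \cite{BFS,BBCO} for related uses. The scattering length emerges from \eqref{eq:dia}, without any regularity of $m$. To keep the error proportional to $N$, rather than to the volume, we measure twice. The first outcome fixes the modulus of our test function, and the second one its phase.

\medskip
\noindent\textbf{Step 4 (Mass constraint).} The conditional particle number fluctuates by about $\sqrt N$. With a magnetic field the GP energy need not be convex in the mass, so these fluctuations could cost much more than the error we allow. We remove them by an integration by parts in the measurement outcome. Theorem \ref{thm:states} is obtained from the positive terms that are left over.

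\medskip
\noindent\textbf{Step 5 (Upper bound).} We use a Jastrow factor \cite{Jastrow} cut off at a small multiple of the healing length, as in \cite{BCGOPS}. A Poincar\'e inequality takes the place of their cluster expansion. A fixed point argument makes the density of the trial state exactly equal to the GP density, and then the fields drop out of the error.

\section{Conditional states}\label{sec:cond}

\subsection{Measuring the low modes}

Let $\cF^{\le N}$ be the part of the bosonic Fock space over $\gH$ with at most $N$ particles. We denote by $c(\xi)$ the annihilation operators, antilinear in $\xi$, by $\cN$ the number operator, and by $\cN_P$ the number of particles in $P\gH$. Put
\[
T=Q+2^{-1/2}P,\qquad c_j(\xi)=c(T^{-j}\xi)\quad(j=0,1,2).
\]
Thus $[c_j(\xi),c_j^*(\xi')]=\langle\xi,(Q+2^jP)\xi'\rangle$. For $\psi\in\cF^{\le N}$ and $z\in P\gH$ define
\[
\psi_z=e^{-\|z\|^2/2}\,e^{c(z)}\,\Gamma(T)\psi,
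\]
where $\Gamma(T)$ acts as $T^{\otimes n}$ on $n$ particles. Let $dz$ be Lebesgue measure on $P\gH$ divided by $\pi^{\Tr P}$.

\begin{lemma}[\textbf{Partial measurement}]\label{lem:meas}\mbox{}\\
For $\psi,\tilde\psi\in\cF^{\le N}$ and $\xi\in\gH$,
\begin{equation}\label{eq:M1}
\int\langle\psi_z,\tilde\psi_z\rangle\,dz=\langle\psi,\tilde\psi\rangle,\qquad(c_j(\xi)\psi)_z=c_{j+1}(\xi)\psi_z .
\end{equation}
If $\xi\in P\gH$, then
\begin{equation}\label{eq:M2}
\int\big\|(c(\xi)-\langle\xi,z\rangle)\psi_z\big\|^2dz=\|\xi\|^2\|\psi\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The map $\xi\mapsto T\xi\oplus2^{-1/2}P\xi$ is an isometry. Its second quantization is an isometry $\mathcal U:\cF(\gH)\to\cF(\gH)\otimes\cF(P\gH)$. If $\tilde c$ denotes the annihilation operators of the second factor, then $\tilde c(\xi)\mathcal U=c(\xi)\mathcal U$ for $\xi\in P\gH$. Therefore $\psi_z=(1\otimes\langle z|)\mathcal U\psi$, where $|z\rangle$ is the normalized coherent state. The first identity in \eqref{eq:M1} is then $\int|z\rangle\langle z|\,dz=1$. The second one follows from $c(\xi)\Gamma(T)=\Gamma(T)c(T\xi)$.

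For \eqref{eq:M2} we use
\[
\int\langle\xi,z\rangle\,|z\rangle\langle z|\,dz=\tilde c(\xi),\qquad\int|\langle\xi,z\rangle|^2\,|z\rangle\langle z|\,dz=\tilde c(\xi)\tilde c^*(\xi).
\]
With $\Phi=\mathcal U\psi$, the left side of \eqref{eq:M2} equals $\|\tilde c(\xi)\Phi\|^2-2\|\tilde c(\xi)\Phi\|^2+\|\tilde c^*(\xi)\Phi\|^2=\|\xi\|^2\|\Phi\|^2$.
\end{proof}

Fix a normalized $N$-particle state $\Psi$ of finite energy. Draw $z$ with law $\|\Psi_z\|^2dz$, write $\E$ for the expectation, and set $\psi=\Psi_z/\|\Psi_z\|$. We define $m\in\gH$, the operators $G,\gamma\ge0$ and the numbers $M,W$ by
\begin{gather*}
\langle\xi,m\rangle=\langle\psi,c_1(\xi)\psi\rangle,\qquad\langle\xi,G\xi\rangle=\|(c_1(\xi)-\langle\xi,m\rangle)\psi\|^2,\\
\gamma=|m\rangle\langle m|+G,\qquad M=\Tr\gamma,\qquad W=\frac12\iint w(x-y)\|c_{1,x}c_{1,y}\psi\|^2\,dx\,dy .
\end{gather*}
Here $c_{1,x}=\sum_i\xi_i(x)c_1(\xi_i)$, and $\langle\xi,\gamma\xi\rangle=\|c_1(\xi)\psi\|^2$. Next, repeat the procedure on $\psi$: draw $z'$ with law $\|\psi_{z'}\|^2dz'$ and let $\psi'=\psi_{z'}/\|\psi_{z'}\|$. Define $m',G',\gamma',W'$ from $\psi'$ and $c_2$ in the same way. We write $\E'$ for the average over $z'$ at fixed $z$.

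By \eqref{eq:M1}, expectations of normal-ordered products of the fields are conserved on average. In particular,
\begin{equation}\label{eq:cons}
\E M=N,\qquad\E\big[\Tr(h\gamma)+W\big]=\langle\Psi,H_N\Psi\rangle,
\end{equation}
\begin{equation}\label{eq:cons2}
\E'm'=m,\qquad\E'\gamma'=\gamma,\qquad\E'W'=W,\qquad\E'G'\le G,
\end{equation}
where the last relation follows from the first two. By \eqref{eq:M2}, for $\xi\in P\gH$,
\begin{equation}\label{eq:var}
\E\Big[\langle\xi,G\xi\rangle+|\langle\xi,m-\sqrt2z\rangle|^2\Big]=2\|\xi\|^2,\qquad\E'\langle\xi,G'\xi\rangle\le4\|\xi\|^2 .
\end{equation}

\begin{lemma}[\textbf{Fluctuations of the mass}]\label{lem:mass}\mbox{}\\
We have $M\le2N$ and $\E(M-N)^2\le N$. For every bounded Lipschitz function $F:P\gH\to\R$,
\begin{equation}\label{eq:ibp}
\big|\E[(M-N)F(z)]\big|\le\sqrt N\,\Lip(F).
\end{equation}
\end{lemma}

\begin{proof}
The number $M$ is the expectation in $\psi$ of $\sum_ic_1^*(\xi_i)c_1(\xi_i)=\cN+\cN_P$, so $M\le2N$. Normal ordering gives
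\[
M^2\le\|(\cN+\cN_P)\psi\|^2\le\sum_{i,k}\|c_1(\xi_i)c_1(\xi_k)\psi\|^2+2M .
\]
By \eqref{eq:M1} the average of the right side is $N(N-1)+2N$. This proves the variance bound.

Write $z=\sum z_i\xi_i$ and $\beta_i(z)=\langle\Psi_z,c(\xi_i)\Psi_z\rangle$, with $i$ restricted to $\eps_i\le15$. The vector $e^{\|z\|^2/2}\Psi_z$ is a polynomial in $\bar z$ on which $\partial/\partial\bar z_i$ acts as $c(\xi_i)$. Also $(\cN+c(z))\Psi_z=N\Psi_z$, because $\Psi$ has exactly $N$ particles. Hence
\[
\sum_i\frac{\partial\beta_i}{\partial z_i}=\langle\Psi_z,(\cN_P-c(z))\Psi_z\rangle=\langle\Psi_z,(\cN_P+\cN-N)\Psi_z\rangle=(M-N)\|\Psi_z\|^2 .
\]
Multiply by $F$, integrate by parts, and use $(\sum_i|\beta_i|^2)^{1/2}\le\sqrt N\|\Psi_z\|^2$.
\end{proof}

\subsection{The pairing estimate}

In the next lemma both outcomes are fixed, with $\Tr(h\gamma')<\infty$. We put
\[
b(\xi)=c_2(\xi)-\langle\xi,m'\rangle,\qquad s(x)=\|b^*(P_x)\psi'\|^2=\langle P_x,G'P_x\rangle+4\|P_x\|^2 .
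\]
By \eqref{eq:Px} and \eqref{eq:var},
\begin{equation}\label{eq:s}
\E's(x)\le C\quad\text{for a.e. }x .
\end{equation}

\begin{lemma}[\textbf{Pairing estimate}]\label{lem:pair}\mbox{}\\
Let $v\in\gH$ with $|v|\le L$, and $B(x,y)=\nu(x-y)v(x)v(y)$. Then
\[
\Tr\big((h-3)QG'\big)+W'\ge\Re\langle B,m'\otimes m'\rangle-g\int|v|^4-Cg\int(1+s)|v|^2 .
\]
\end{lemma}

\begin{proof}
Let $S(x,y)=\langle\psi',b_xb_y\psi'\rangle$. This is a symmetric function in $\gH\otimes\gH$, and $\langle\psi',c_{2,x}c_{2,y}\psi'\rangle=m'(x)m'(y)+S(x,y)$.

\medskip
\noindent\textbf{The interaction.} The Cauchy-Schwarz inequality gives $W'\ge\frac12\iint w\,|m'\otimes m'+S|^2$. We apply $|\alpha|^2\ge2\Re\,\bar\beta\alpha-|\beta|^2$ with $\beta=f_0(x-y)v(x)v(y)$ and find
\begin{equation}\label{eq:p1}
W'\ge\Re\langle B,m'\otimes m'+S\rangle-\frac12\iint(\nu f_0)(x-y)|v(x)v(y)|^2 .
\end{equation}

\medskip
\noindent\textbf{Low modes.} Let $r(y)=\|\sum_{\eps_i>15}\xi_i(y)b(\xi_i)\psi'\|^2$, so that $\int r=\Tr QG'$. Moving $b(P_x)$ to the left of the scalar product, we get
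\[
|(P\otimes P)S|(x,y)\le\sqrt{s(x)s(y)},\qquad|(P\otimes Q)S|(x,y)\le\sqrt{s(x)r(y)} .
\]
Since $\int\nu=2g$ and $2gL^2=3$, it follows that
\begin{equation}\label{eq:p2}
\big|\langle B,(1-Q\otimes Q)S\rangle\big|\le4g\int s|v|^2+3\Tr QG' .
\end{equation}

\medskip
\noindent\textbf{High modes.} All indices now satisfy $\eps_i>15$. Put
\[
\kappa_i=\eps_i-7\ge8,\qquad B_{ij}=\langle\xi_i\otimes\xi_j,B\rangle,\qquad k_{ij}=\frac{B_{ij}}{\kappa_i+\kappa_j}.
\]
The matrix $(B_{ij})$ has operator norm at most $L^2\int\nu=3$. From
\[
\sqrt{\kappa_i}\,k_{ij}=\int_0^\infty\sqrt{\kappa_i}\,e^{-t\kappa_i}B_{ij}\,e^{-t\kappa_j}\,dt
\]
and the Cauchy-Schwarz inequality in $t$, the matrix $(\sqrt{\kappa_i}\,k_{ij})$ has norm at most $3\cdot2^{-1/2}\cdot16^{-1/2}<1$. On $Q\gH$ the operators $b$ obey the canonical commutation relations. Using the symmetry of $B$ and $S$, we obtain
\begin{align}
0&\le\sum_i\kappa_i\Big\|\Big(b(\xi_i)+\sum_jk_{ij}b^*(\xi_j)\Big)\psi'\Big\|^2\notag\\
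&=\Tr\big((h-7)QG'\big)+\Re\langle B,(Q\otimes Q)S\rangle+\frac12\sum_{i,j}\frac{|B_{ij}|^2}{\kappa_i+\kappa_j}
+\sum_i\kappa_i\Big\|\sum_j\bar k_{ij}b(\xi_j)\psi'\Big\|^2\notag\\
&\le\Tr\big((h-6)QG'\big)+\Re\langle B,(Q\otimes Q)S\rangle+\frac12\sum_{i,j}\frac{|B_{ij}|^2}{\kappa_i+\kappa_j}.\label{eq:p3}
\end{align}

For $t\ge30$ one has $(t-14)^{-1}\le(t+2)^{-1}+32(t+2)^{-2}$. The last sum is therefore at most $\langle B,(\mathcal R+32\mathcal R^2)B\rangle$, where $\mathcal R=(h_1+h_2+2)^{-1}$. By \eqref{eq:dia}, the kernel of $\mathcal R+32\mathcal R^2$ is dominated by that of $\mathcal R_0+32\mathcal R_0^2$, where $\mathcal R_0=(2-\Delta_x-\Delta_y)^{-1}$ on $\R^6$. For a symmetric kernel $\mathcal K\ge0$, a function $\nu\ge0$ and a real function $\chi$, the Schur test gives $\langle\nu\chi,\mathcal K\nu\chi\rangle\le\int\chi^2\,\nu\,\mathcal K\nu$. We apply this with $\nu=\nu(x-y)$ and $\chi=|v(x)v(y)|$. On functions of $x-y$ the operator $\mathcal R_0$ acts as $(2-2\Delta)^{-1}$. The kernel of $(2-2\Delta)^{-2}$ is bounded, so $(2-2\Delta)^{-2}\nu\le Cg$. Lemma \ref{lem:scat}(i) now yields
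\begin{equation}\label{eq:p4}
\sum_{i,j}\frac{|B_{ij}|^2}{\kappa_i+\kappa_j}\le\iint\big(\nu\,(1-f_0+Cg)\big)(x-y)\,|v(x)v(y)|^2 .
\end{equation}

\medskip
\noindent\textbf{Conclusion.} Combine \eqref{eq:p1}--\eqref{eq:p4}. The terms containing $f_0$ cancel, and
\[
\frac{1+Cg}2\iint\nu(x-y)|v(x)v(y)|^2\le g(1+Cg)\int|v|^4\le g\int|v|^4+Cg\int|v|^2 .\qedhere
\]
\end{proof}

We now average over the second outcome.

\begin{proposition}[\textbf{Conditional energy}]\label{pro:cond}\mbox{}\\
Let $\phi=\hat m$. For almost every $z$,
\begin{multline*}
\Tr(h\gamma)+W\ge\cE(\phi)+3\big(\|m\|^2-\|\phi\|^2\big)+\Tr\big((hP+3Q)G\big)\\
-C(g+\eta)\Tr\big((h+1)\gamma\big).
\end{multline*}
\end{proposition}

\begin{proof}
Let $t=|\phi|=\min\{|m|,L\}$. We use Lemma \ref{lem:pair} with $v=t\,m'/|m'|$, where $m'/|m'|:=1$ if $m'=0$. Since $|v|=t$ does not depend on $z'$, \eqref{eq:cons2} and \eqref{eq:s} give
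\begin{equation}\label{eq:c1}
\Tr\big((h-3)QG\big)+W\ge\E'\iint\nu(x-y)\,t(x)t(y)\,|m'(x)||m'(y)|-g\int t^4-Cg\|m\|^2 .
\end{equation}
We have $\nu\le w$ and $\int\nu=2g$, so $\int\nu\min\{1,|x|^2\}\le Cg\eta$. Hence, for real $\chi\in H^1$,
\begin{equation}\label{eq:c2}
\iint\nu(x-y)\,(\chi(x)-\chi(y))^2\le Cg\eta\|\chi\|_{H^1}^2 .
\end{equation}
Moreover $\E'|m'|^2\ge|m|^2$ pointwise, and therefore
\[
\E'|m'(x)||m'(y)|\ge|m(x)||m(y)|-\tfrac12\E'\big(|m'(x)|-|m'(y)|\big)^2 .
\]
Insert this in \eqref{eq:c1}. Then apply \eqref{eq:c2} to $\chi=|m'|$ and to $\chi=t|m|$, which is a $2L$-Lipschitz function of $|m|$. The averaged double integral in \eqref{eq:c1} is thus at least
\[
2g\int t^2|m|^2-Cg\eta L^2\Big(\E'\big\||m'|\big\|_{H^1}^2+\big\||m|\big\|_{H^1}^2\Big).
\]
By \eqref{eq:dia} and \eqref{eq:cons2} the error is at most $C\eta\Tr((h+1)\gamma)$. It remains to add $\langle m,hm\rangle+\Tr((hP+3Q)G)$ to both sides and to use the second inequality in \eqref{eq:trunc}.
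\end{proof}

\section{Energy lower bound and structure of states}\label{sec:lower}

\subsection{Properties of the Gross-Pitaevskii functional}

Let $\mathcal B$ be the set of $\phi$ in the form domain of $h$ with $\|\phi\|^2\le N$. We define a chemical potential and the corresponding energy excess by
\[
\lambda=\sup_{\phi\in\mathcal B,\ \|\phi\|^2<N}\frac{N-\cE(\phi)}{N-\|\phi\|^2},\qquad\cD(\phi)=\cE(\phi)+\lambda(N-\|\phi\|^2)-N .
\]
Thus $\cD\ge0$ on $\mathcal B$. We also put
\[
K=(\lambda-h)_+,\qquad d(\phi_1,\phi_2)=\|K^{1/2}(\phi_1-\phi_2)\|,\qquad J(\phi)=\sqrt g\,\|\phi\|_4^2 .
\]

\begin{lemma}[\textbf{Chemical potential and stability}]\label{lem:GP}\mbox{}\\
We have $1\le\lambda\le2$ and $\Tr K\le CgN$. Every minimizer of $\cE$ at mass $N$ satisfies $|\phi|\le L$. For $\phi_1,\phi_2\in\mathcal B$,
\begin{equation}\label{eq:stab}
|J(\phi_1)-J(\phi_2)|\le\sqrt{2\cD(\phi_1)}+\sqrt{2\cD(\phi_2)}+d(\phi_1,\phi_2).
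\end{equation}
\end{lemma}

\begin{proof}
Taking $\phi=0$ gives $\lambda\ge1$. Normalizing $\phi\in\mathcal B$ shows $\cE(\phi)\ge\|\phi\|^4/N$, whence $\lambda\le2$. For a minimizer, \eqref{eq:trunc} and $\cD(\hat\phi)\ge0$ give $N\ge N+(3-\lambda)(N-\|\hat\phi\|^2)$, so $\hat\phi=\phi$.

Let $\lambda'<\lambda$. The functional $\cE(\phi)+\lambda'(N-\|\phi\|^2)$ attains its minimum on $\mathcal B$ at some $\phi$. This minimum is less than $N$, so $\|\phi\|^2<N$. Adding the second variations in the directions $\xi$ and $i\xi$ gives $h-\lambda'+4g|\phi|^2\ge0$. We sum this over the eigenfunctions with $\eps_i<\lambda'$ and use \eqref{eq:Px}:
\[
\Tr(\lambda'-h)_+\le4g\int|\phi(x)|^2\|P_x\|^2dx\le CgN .
\]
Now let $\lambda'\to\lambda$.

Finally, put $\phi_\pm=(\phi_1\pm\phi_2)/2$. Since $J$ is convex and non-negative,
\begin{align*}
\tfrac12\big(\cD(\phi_1)+\cD(\phi_2)\big)-\cD(\phi_+)
&=\langle\phi_-,(h-\lambda)\phi_-\rangle+\tfrac12\big(J(\phi_1)^2+J(\phi_2)^2\big)-J(\phi_+)^2\\
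&\ge-\tfrac14d(\phi_1,\phi_2)^2+\tfrac14\big(J(\phi_1)-J(\phi_2)\big)^2 .
\end{align*}
As $\cD(\phi_+)\ge0$, this proves \eqref{eq:stab}.
\end{proof}

\subsection{Restoring the mass constraint}

We return to the random field $\phi=\hat m$ and introduce
\[
\tau=M/N,\qquad Y=\|m\|^2-\|\phi\|^2+\Tr QG\ge\|m-\phi\|^2 .
\]
If $\tau\ge3/4$, we put $\tilde\phi=\phi/\sqrt\tau\in\mathcal B$ and $D=\cD(\tilde\phi)$. Otherwise we put $D=0$.

\begin{proposition}[\textbf{Lower bound with remainder}]\label{pro:lower}\mbox{}\\
For every normalized $\Psi$ of finite energy,
\[
\tfrac14\E D+\tfrac12\E Y\le\langle\Psi,H_N\Psi\rangle-N+C(g+\eta)\big(N+\langle\Psi,H_N\Psi\rangle\big).
\]
\end{proposition}

The left side is non-negative, so this implies \eqref{eq:lower}.

\begin{proof}
Since $\lambda\le2$, we have $K=PKP$ and $hP+3Q\ge\lambda-K+Q$. By \eqref{eq:var} and Lemma \ref{lem:GP},
\begin{equation}\label{eq:KG}
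\E\big[\Tr KG+d(m,\sqrt2z)^2\big]=2\Tr K\le CgN .
\end{equation}
Averaging Proposition \ref{pro:cond} and using \eqref{eq:cons}, we get
\begin{equation}\label{eq:XY}
\E X+\E Y\le\langle\Psi,H_N\Psi\rangle-N+C(g+\eta)\big(N+\langle\Psi,H_N\Psi\rangle\big),
\end{equation}
where $X=\cE(\phi)+\lambda(M-\|\phi\|^2)-M$.

\medskip
\noindent\textbf{A Lipschitz multiplier.} By Sobolev's inequality there is an absolute constant $C_0$ such that $J\le\bar J:=C_0\sqrt g\,N$ on the part of $\mathcal B$ where $\cD\le N$. Where $\cD>N$ we have $J^2\le N+\cD\le2\cD$. Thus
\begin{equation}\label{eq:J0}
0\le J^2-\min\{J,\bar J\}^2\le2\cD\quad\text{on }\mathcal B .
\end{equation}
For $y\in\gH$ and $z\in P\gH$ define
\[
\tilde J(y)=\inf_{\phi_1\in\mathcal B}\Big\{J(\phi_1)+\sqrt{2\cD(\phi_1)}+d(y,\phi_1)\Big\},\qquad F(z)=\min\{\tilde J(\sqrt2z),\bar J\}^2 .
\]
The function $\tilde J$ is $1$-Lipschitz with respect to $d$. By \eqref{eq:stab}, $|\tilde J-J|\le\sqrt{2\cD}$ on $\mathcal B$. Since $\|K\|\le CgN$, we have $\Lip(F)\le C\bar J\|K\|^{1/2}\le CgN^{3/2}$, and \eqref{eq:ibp} gives
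\begin{equation}\label{eq:F}
\big|\E[(\tau-1)F(z)]\big|\le CgN .
\end{equation}

\medskip
\noindent\textbf{A pointwise bound.} We claim that
\begin{equation}\label{eq:X}
X\ge\tfrac14D+(\tau-1)F(z)-\tfrac18d(\phi,\sqrt2z)^2-CgN^2(\tau-1)^2 .
\end{equation}
If $\tau<3/4$, this holds because $(\tau-1)F\le0$, $(\tau-1)^2\ge1/16$ and
\[
X\ge\langle\phi,(h-\lambda)\phi\rangle\ge-\|K\|\,\|\phi\|^2\ge-CgN^2 .
\]
If $\tau\ge3/4$, let $J_0=\min\{J(\tilde\phi),\bar J\}$. By scaling and \eqref{eq:J0},
\[
X=\tau D+\tau(\tau-1)J(\tilde\phi)^2\ge\tfrac\tau2D+\tau(\tau-1)J_0^2\ge\tfrac38D+(\tau-1)J_0^2 .
\]
Furthermore,
\[
|J_0^2-F(z)|\le2\bar J\,|J(\tilde\phi)-\tilde J(\sqrt2z)|\le2\bar J\Big(\sqrt{2D}+d(\tilde\phi,\phi)+d(\phi,\sqrt2z)\Big),
\]
and $d(\tilde\phi,\phi)\le\|K\|^{1/2}\sqrt N\,|\sqrt\tau-1|\le C\sqrt g\,N|\tau-1|$. Therefore
\[
|\tau-1|\,|J_0^2-F(z)|\le\tfrac18D+\tfrac18d(\phi,\sqrt2z)^2+CgN^2(\tau-1)^2,
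\]
which proves \eqref{eq:X}.

\medskip
\noindent\textbf{Conclusion.} As $\|K\|\le2$, we have $d(\phi,\sqrt2z)^2\le4Y+2d(m,\sqrt2z)^2$. We average \eqref{eq:X}, using \eqref{eq:KG}, \eqref{eq:F} and $\E(\tau-1)^2\le1/N$. This gives $\E X\ge\frac14\E D-\frac12\E Y-CgN$, and we insert it in \eqref{eq:XY}.
\end{proof}

\subsection{Density matrices}

\begin{proof}[Proof of Theorem \ref{thm:states}]
Fix a normalized GP minimizer $u_0$. If $\theta>1$ we take for $\mu$ the point mass at $u_0$, so assume $\theta\le1$. Note that $\theta\ge1/N$, since $\inf h\le\eGP$. Let $n=M-\|\phi\|^2=Y+\Tr PG$. Proposition \ref{pro:lower} and \eqref{eq:var} give
\[
\E D+\E n\le CN\theta .
\]
By this and Lemma \ref{lem:mass}, the event $\mathcal A=\{\tau\ge3/4,\ n\le N/4\}$ has probability at least $1-C\theta$. Put $u=\phi/\|\phi\|$ on $\mathcal A$ and $u=u_0$ elsewhere, and let $\mu$ be the law of $u$.

On $\mathcal A$ we have $\|\phi\|^2\ge N/2$ and $\sqrt N\,u=(1+n/\|\phi\|^2)^{1/2}\tilde\phi$. Hence
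\[
N\cE_{\rm GP}(u)\le(1+2n/N)^2(N+D)\le N+C(n+D),
\]
which gives the first bound in \eqref{eq:states}.

On $\mathcal A$ we also have $\|m-\sqrt Nu\|\le\sqrt n+(n+|M-N|)/\sqrt N$. Outside $\mathcal A$ this norm is at most $3\sqrt N$. Consider the map $\mathbf c\,\psi=\sum_i\xi_i\otimes c_1(\xi_i)\psi$ from $\cF^{\le N}$ to $\gH\otimes\cF^{\le N}$, whose norm is at most $\sqrt{2N}$. Since $\Tr G\le n$, we obtain
\begin{equation}\label{eq:field}
\E\big\|\mathbf c\,\psi-\sqrt N\,u\otimes\psi\big\|^2=\E\big[\Tr G+\|m-\sqrt Nu\|^2\big]\le CN\theta .
\end{equation}
Iterating $\mathbf c$ on the Fock space factor, we have by \eqref{eq:M1}
\[
\frac{N!}{(N-k)!}\,\gamma_\Psi^{(k)}=\E\,\Tr_{\cF}|\mathbf c^k\psi\rangle\langle\mathbf c^k\psi| .
\]
For $k=1$, this identity and \eqref{eq:field} imply \eqref{eq:depl}. For general $k$, a telescopic sum gives
\[
\big\|\mathbf c^k\psi-N^{k/2}u^{\otimes k}\otimes\psi\big\|\le k(2N)^{(k-1)/2}\big\|\mathbf c\,\psi-\sqrt N\,u\otimes\psi\big\| .
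\]
The second bound in \eqref{eq:states} follows from \eqref{eq:field} and $0\le1-N^{-k}N!/(N-k)!\le k^2/N$.
\end{proof}

\section{Energy upper bound}\label{sec:upper}

Let $u$ be a normalized GP minimizer and $p=|u|^2$. Lemma \ref{lem:GP} and Sobolev's inequality give
\[
N\|p\|_\infty\le\frac3{2g},\qquad\|p\|_2\le C .
\]
We take $f$ and $q$ from Lemma \ref{lem:scat}(ii). We fix $\ell$ to be an absolute constant so small that $N\|p\|_\infty\|q\|_1\le1/100$, and we assume $a\le\ell/2$.

\subsection{Correlations in a Jastrow state}

Let $\sigma\le2p$ be a probability density. For $n\le N$ consider the probability measure
\[
d\PP_n=\frac1{Z_n}\prod_{1\le i<j\le n}f(x_i-x_j)^2\prod_{i=1}^n\sigma(x_i)\,dx_i,
\]
with expectation $\E_n$ and $Z_0=1$. Put $\Pi_x=\prod_{j\le n}f(x-x_j)^2$ and $\Theta_n(x)=\E_n\Pi_x$. Let $p_k$ be the $k$-point marginal density of $\PP_N$. The next proof uses the standard passage from Dobrushin's condition to a Poincar\'e inequality; see \cite{Wu}.

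\begin{lemma}[\textbf{Factorization of marginals}]\label{lem:fact}\mbox{}\\
We have $1/2\le\Theta_n\le1$ and $p_1=\sigma\Theta_{N-1}/\int\sigma\Theta_{N-1}$. For $k=2,3$ with $k\le N$, uniformly in the points,
\[
p_k(x_1,\dots,x_k)=(1+O(g))\prod_{i\le k}p_1(x_i)\prod_{i<j\le k}f(x_i-x_j)^2 .
\]
\end{lemma}

\begin{proof}
The number $\alpha=\|q*\sigma\|_\infty$ satisfies both $\alpha\le1/(50N)$ and $\alpha\le2\|q\|_2\|p\|_2\le Cg$. For any values of the other variables, the conditional density of $x_i$ is proportional to $\sigma(x)\prod_{j\ne i}(1-q(x-x_j))$. This function has integral at least $1-N\alpha\ge1/2$, so the conditional density is at most $2\sigma$. It follows that $\Theta_n\ge1-2N\alpha\ge1/2$. Moreover, moving one other point changes the conditional density by at most $8\alpha$ in $L^1$.

Let $\E^{(i)}$ be the conditional expectation given all variables except $x_i$, and let $\osc_jF$ be the maximal oscillation of a bounded real function $F$ in $x_j$. Then $\osc_i\E^{(i)}F=0$ and
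\[
\osc_j\E^{(i)}F\le\osc_jF+4\alpha\osc_iF\qquad(j\ne i).
\]
Since $4\alpha n\le1/2$, the operator $\mathcal K=n^{-1}\sum_i\E^{(i)}$ contracts $\sum_j\osc_jF$ by the factor $1-1/(2n)$. Hence $\|\mathcal K^tF-\E_nF\|_\infty\le C_F(1-1/(2n))^t$ for all integers $t\ge0$. As $\mathcal K$ is self-adjoint and non-negative on $L^2(\PP_n)$, the spectral measure of $F-\E_nF$ is supported in $[0,1-1/(2n)]$. This yields
\[
\Var_nF\le2\sum_{i=1}^n\E_n\big(F-\E^{(i)}F\big)^2 .
\]
Deleting the $i$-th factor changes $\Pi_x$ by at most $q(x-x_i)$, so
\[
\Var_n\Pi_x\le4N\|\sigma\|_\infty\|q\|_2^2\le Cg .
\]
Since $0\le\Pi_x\le1$, we conclude that $\E_n\prod_{i\le k}\Pi_{y_i}=\prod_{i\le k}\Theta_n(y_i)+O(g)$ for $k\le3$.

Integrating separately over the last variable gives $Z_{n+1}/Z_n=\int\sigma\Theta_n$ and
\[
\Theta_{n+1}(x)=\frac{\int\sigma(y)(1-q(x-y))\,\E_n[\Pi_x\Pi_y]\,dy}{\int\sigma\Theta_n}=\Theta_n(x)+O(g).
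\]
The lemma now follows from the exact formula
\[
p_k(y_1,\dots,y_k)=\frac{Z_{N-k}}{Z_N}\prod_{i\le k}\sigma(y_i)\prod_{i<j\le k}f(y_i-y_j)^2\ \E_{N-k}\prod_{i\le k}\Pi_{y_i}.\qedhere
\]
\end{proof}

\subsection{A trial state with the Gross-Pitaevskii density}

\begin{proof}[Proof of \eqref{eq:upper}]
Consider the functions $\Theta:\R^3\to[1/2,1]$ with $\Lip(\Theta)\le N\Lip(q)$. They form a convex set which is compact for locally uniform convergence. To such a function we associate the probability density $\sigma=(p/\Theta)/\int(p/\Theta)\le2p$, and then the function $\Theta_{N-1}$. This map sends the set into itself. It is continuous, because $\sigma\in L^1$ depends continuously on $\Theta$. By the Schauder-Tychonoff theorem it has a fixed point $\Theta$, and for this choice $p_1=p$.

Let $\Psi$ be the normalized multiple of
\[
\prod_{i=1}^N\frac{u(x_i)}{\sqrt{\Theta(x_i)}}\prod_{i<j}f(x_i-x_j).
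\]
It is symmetric and belongs to the form domain, being the product of $u^{\otimes N}$ and a bounded Lipschitz function. Its square modulus is the density of $\PP_N$. Write $x=x_1$ and $\Psi=u(x)\chi\Psi'(x_2,\dots,x_N)$, where $\chi=(\Pi_x/\Theta(x))^{1/2}$ and $|\Psi'|^2$ is the density of $\PP_{N-1}$. For every $x$ we have $\E_{N-1}\chi^2=1$, hence $\E_{N-1}\chi\nabla_x\chi=0$ almost everywhere. The cross term in the kinetic energy thus vanishes, and
\[
\langle\Psi,h_1\Psi\rangle=\langle u,hu\rangle+\int p(x)\,\E_{N-1}|\nabla_x\chi|^2\,dx .
\]

The measure $\chi^2\PP_{N-1}$ is the conditional law of $\PP_N$ given $x_1=x$. Under this law $\nabla_x\chi/\chi$ has mean zero, and it differs from $\sum_{j\ge2}(\nabla f/f)(x-x_j)$ by a function of $x$ alone. So $\E_{N-1}|\nabla_x\chi|^2$ is the conditional variance of this sum. For $N\ge3$, Lemma \ref{lem:fact} gives
\[
\Big|p_3(x,y,z)-\frac{p_2(x,y)p_2(x,z)}{p(x)}\Big|\le p(x)p(y)p(z)f(x-y)^2f(x-z)^2\big(q(y-z)+Cg\big).
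\]
By Young's inequality, the off-diagonal terms in the variance therefore contribute at most
\[
N^2\|p\|_\infty^2\Big(\|\nabla f\|_{4/3}^2\|q\|_2+Cg\|\nabla f\|_1^2\Big)\le Cg .
\]
The diagonal terms and the interaction energy per particle together contribute at most
\begin{multline*}
(N-1)\iint p_2(x,y)\Big(\frac{|\nabla f|^2}{f^2}+\frac w2\Big)(x-y)\,dx\,dy\\
\le(1+Cg)N\int p^2\int\Big(|\nabla f|^2+\frac12wf^2\Big)\le(1+Cg)Ng\int|u|^4 .
\end{multline*}
Altogether $E_N/N\le(1+Cg)\cE_{\rm GP}(u)+Cg\le1+Cg$.
\end{proof}

\section{Consequences and optimality}

We now return to general units and to the general assumptions \eqref{eq:AV} and \eqref{eq:w}.

\subsection{The Gross-Pitaevskii limit}

\begin{corollary}[\textbf{Gross-Pitaevskii scaling}]\label{cor:GP}\mbox{}\\
Let the interaction be $N^2w(N\cdot)$, with $w$ fixed and satisfying \eqref{eq:w}.

{\rm(i)} For every $e_1>0$, $E_N/N-\eGP\to0$ uniformly over all $(\Omega,A,V)$ with $\eGP\le e_1$. If $|x|w$ is integrable outside a ball, then $E_N=N\eGP+O(1)$, with the same uniformity.

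{\rm(ii)} Let $h$ be fixed with compact resolvent, and let $\Psi_N$ be normalized with $\langle\Psi_N,H_N\Psi_N\rangle/N\to\eGP$. Then there is a probability measure $\mu$ on the set $\cM$ of GP minimizers such that, along a subsequence, $\gamma^{(k)}_{\Psi_N}\to\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\,d\mu$ in trace norm for all $k$.
\end{corollary}

\begin{proof}
If $w$ has scattering length $a_0$, the scaled interaction has $a=a_0/N$. Let $w$ be integrable for $|x|>R_0$. Taking $R=R_0/N$ in \eqref{eq:eta} gives
\[
\eta\le\frac{R_0^2e_1}{N^2}+\frac1{a_0}\int_{|x|>R_0}\min\Big\{1,\frac{e_1|x|^2}{N^2}\Big\}w(x)\,dx .
\]
This tends to zero, and it is $O(1/N)$ under the moment condition. Thus (i) follows from Theorem \ref{thm:energy}.

In (ii) we have $\theta\to0$. The sublevel sets of $\cE_{\rm GP}$ on the unit sphere are compact, so the measures from Theorem \ref{thm:states} are tight. By lower semicontinuity, any weak limit $\mu$ satisfies $\int\cE_{\rm GP}\,d\mu\le\eGP$, and hence is supported on $\cM$. We pass to the limit in \eqref{eq:states}.
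\end{proof}

If in addition the moment condition holds and $\cE_{\rm GP}(u)-\eGP\ge\kappa\,{\rm dist}(u,\cM)^2$ on the unit sphere for some $\kappa>0$, then \eqref{eq:depl} shows that in a ground state the expected number of particles orthogonal to the span of $\cM$ is bounded in $N$.

\subsection{Optimality of the error terms}\label{sec:sharp}

In the following examples $A=V=0$.

\medskip
\noindent\textbf{The term $a\sqrt{\eGP}$ in the lower bound.} Take hard spheres with $a\le1$, and let $\Omega$ be a union of $N$ unit balls at mutual distances larger than $1$. Putting one particle in each ball gives $E_N=N\pi^2$. On the other hand $\int|u|^4\ge|\Omega|^{-1}$ for normalized $u$, so that $\pi^2+3a\le\eGP\le\pi^2+Ca$. Thus $1-E_N/(N\eGP)\ge a\sqrt{\eGP}/C$ for every $N$, while $\eta\le Ca^2$.

\medskip
\noindent\textbf{The term $a\sqrt{\eGP}$ in the upper bound.} For hard spheres in large cubes at density $\rho$, the Lee-Huang-Yang lower bound \cite{FS2} states that
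\[
\lim\frac{E_N}N\ge4\pi a\rho\Big(1+\Big(\frac{128}{15\sqrt\pi}-o(1)\Big)\sqrt{\rho a^3}\Big)\qquad\text{as }\rho a^3\to0 .
\]
Since $\eGP\to4\pi a\rho$, the error in \eqref{eq:upper} is attained up to a constant. Some smallness condition is needed there, because $E_N=\infty$ beyond close packing.

\medskip
\noindent\textbf{The term $R^2\eGP$.} Let $\Omega$ be the unit ball and $w=8\pi U_R/N$, where $U_R$ is the normalized indicator function of $\{|x|\le R\}$. As $N\to\infty$ at fixed $R$, we have $Na\to1$ and $a\sqrt{\eGP}\to0$. Let $u$ minimize the limiting functional, and $p=|u|^2$. The trial state $u^{\otimes N}$ gives
\[
\limsup_{N\to\infty}\Big(\frac{E_N}N-\eGP\Big)\le-2\pi\int U_R(y)\,\|p(\cdot+y)-p\|_2^2\,dy\le-R^2/C
\]
for small $R$.

\subsection{Two dimensions}

Let now $\Omega\subset\R^2$, with $A$ and $V$ as in \eqref{eq:AV}. Let $w\not\equiv0$ be radial, with values in $[0,\infty]$, and supported in $\{|x|\le R\}$. Its scattering length $a$ is defined by requiring that the suitably normalized zero-energy solution $f_\circ$ equal $\log(|x|/a)$ for $|x|\ge R$; see \cite[Appendix C]{LSSY}. For $A=0$ the leading order of the energy was derived in \cite{LSY01}.

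\begin{theorem}[\textbf{Universal bound in two dimensions}]\label{thm:2D}\mbox{}\\
For every $\kappa>0$ there is $C_\kappa>0$ with the following property. Let $g>0$ and $e=\inf_{\|u\|=1}\big(\langle u,hu\rangle+Ng\int|u|^4\big)$. If
\[
\Big|\frac{4\pi}g-\log\frac1{a^2e}\Big|\le\kappa,\qquad g+R^2e\le\frac1{C_\kappa},
\]
then $|E_N-Ne|\le C_\kappa Ne\,(g+R^2e)$.
\end{theorem}

\begin{proof}
The reductions of Section \ref{sec:overall} apply with $g$ kept fixed and $\kappa$ increased by one. Apart from Lemma \ref{lem:scat}, the proofs of \eqref{eq:lower} and \eqref{eq:upper} use the dimension only through \eqref{eq:dia}, its three consequences, and the boundedness of the kernel of $(2-2\Delta)^{-2}$. All of these hold in $\R^2$, and $\eta$ is replaced by $R^2e$. It remains to construct the functions of Lemma \ref{lem:scat}. For bounded $w$, the function $f_\circ$ is positive and radially non-decreasing, $\int wf_\circ=4\pi$, and
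\begin{equation}\label{eq:2D}
f_\circ(x)=\frac1{4\pi}\int\log\frac{|x-y|}a\,(wf_\circ)(y)\,dy .
\end{equation}

For the lower bound we use the coupling $g'=g(1-(\kappa+4)g)$. Its GP energy $e'$ satisfies $(g'/g)e\le e'\le e$, and we choose units with $e'=1$. Then $R\le1/2$ and $2\pi/g'\ge1+\log(1/a)$. The kernel of $(2-2\Delta)^{-1}$ is at most $(1+\log(1/|x|))/(4\pi)$ for $|x|\le1$. By \eqref{eq:2D}, the function $f_0=g'f_\circ/(2\pi)$ therefore satisfies Lemma \ref{lem:scat}(i) with $g'$ in place of $g$.

For the upper bound we choose units with $e=1$. For $R\le\ell\le1$ put $f=\min\{1,f_\circ/\log(\ell/a)\}$. This function equals $1$ for $|x|\ge\ell$, and for $|x|\le\ell$
\[
1-f(x)=\frac1{4\pi\log(\ell/a)}\int\log\frac\ell{|x-y|}\,(wf_\circ)(y)\,dy .
\]
If $g$ is small in terms of $\ell$ and $\kappa$, then $1/\log(\ell/a)\le g$, and Minkowski's inequality gives the norm bounds of Lemma \ref{lem:scat}(ii) with absolute constants. Finally, an integration by parts gives
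\[
\int|\nabla f|^2+\tfrac12wf^2=\frac{2\pi}{\log(\ell/a)}\le g\big(1+C(\kappa+1)g/\ell\big).\qedhere
\]
\end{proof}

\end{document}
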